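\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rnk}{\mathrm{rank}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}

\title{Thin Common Independent Sets\\ with an Application to Matroid Intersection Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a set of $n$ elements can be partitioned into $\Delta$ independent sets in each of two matroids. Aharoni and Berger conjectured that it can then be partitioned into $\Delta+1$ common independent sets. We prove this up to a polylogarithmic additive term: $\Delta+O(\log^2 n\cdot\log^2\Delta)$ common independent sets suffice, and they can be found in deterministic polynomial time. The best earlier bounds were $2\Delta$ [Aharoni and Berger, 2006] and $\Delta+O(\Delta^{4/5}\log^{1/5}n)$ [Arndt, Moseley, Pruhs, Swamy, and Zlatin, 2026].

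The proof uses the \emph{density-based decomposition} [Huang and Sellier, 2023], which breaks a matroid into pieces whose densities behave like vertex degrees. Our structural result gives a common independent set that almost spans the densest pieces of both matroids and is \emph{thin}, meaning that its removal hardly lowers the number of disjoint bases in those pieces. Such a set replaces the matching that covers all vertices of maximum degree in the proof of K\H{o}nig's edge-coloring theorem.
\end{abstract}

\section{Introduction}

In the matroid intersection coloring problem we are given two loopless matroids $\M_1$ and $\M_2$ on a ground set $V$, and we want to partition $V$ into as few common independent sets as possible. This number is denoted by $\chi(\M_1\cap\M_2)$, and the analogous number for one matroid by $\chi(\M)$. Throughout the paper, $n=|V|$ and $\Delta=\max(\chi(\M_1),\chi(\M_2))$.

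Clearly $\chi(\M_1\cap\M_2)\ge\Delta$. For two partition matroids equality holds, by K\H{o}nig's edge-coloring theorem. It can fail in general: the graphic matroid of $K_4$, together with the partition of its edges into three perfect matchings, has $\Delta=2$ and needs three colors. The central conjecture on the problem says that nothing worse can happen.

\begin{conjecture}[Aharoni and Berger, see \cite{AB,ABZ}]\label{conj}
For any two loopless matroids, $\chi(\M_1\cap\M_2)\le\Delta+1$.
\end{conjecture}

We show that the gap between the two sides is at most polylogarithmic in $n$. We first present the structural result behind this bound, and then the bound itself.

\paragraph*{Structural Result for Removing One Color}

A bipartite graph is edge-colored by repeatedly removing a matching that covers the vertices of maximum degree. To imitate this we need vertices and degrees in a matroid. We take them from Huang and Sellier~\cite{HS}, who introduced them to build sparsifiers. One selects a densest set, contracts it, and repeats. The minors obtained in this way act as vertices, and their densities act as degrees.

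\begin{definition}\label{def:density}
Let $N$ be a loopless matroid on a non-empty set $V(N)$. Its \emph{density} is $\rho(N)=|V(N)|/\rnk(N)$. The \emph{maximum density} and the \emph{strength} of a vector $w\ge0$ in $N$ are
\[
\rho^+_N(w)=\max_{\emptyset\ne U\subseteq V(N)}\frac{w(U)}{\rnk_N(U)},\qquad
\sigma_N(w)=\min_{\substack{U\subseteq V(N)\\ \rnk_N(U)<\rnk(N)}}\frac{w(V(N)\setminus U)}{\rnk(N)-\rnk_N(U)} .
\]
For a set $R$, these quantities refer to the indicator vector of $R\cap V(N)$. We call $N$ \emph{uniformly dense} if $\rho^+_N(V(N))=\rho(N)$; in that case $\sigma_N(V(N))=\rho(N)$ too. A \emph{decomposition} of a set $X$ is a family of uniformly dense matroids, called \emph{pieces}, whose ground sets partition $X$.
\end{definition}

A piece differs from a vertex in one important way: removing a base need not lower its maximum density by one. The graphic matroid of $K_p$ has density $p/2$, and removing a star leaves density $(p-1)/2$. The fault of the star is that it empties a cut, so that the strength drops to zero. We will see that it is enough to remove sets that barely lower the strength. We call them \emph{thin}, by analogy with thin spanning trees.

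\begin{theorem}\label{thm:thin}
Let $\N_1,\N_2$ be two decompositions of a set $X$ with $|X|\le n$, in which all pieces have density at most $D$. Let $K,T,g$ be positive integers such that, with $a=80KT$,
\[
T\ge40\ln D\qquad\text{and}\qquad \max(a,\log_2n)\le g\le D/10 .
\]
Call a piece \emph{critical} if its density is at least $D-g$. Give each critical piece an integer \emph{level}, using at most $K$ different levels. Then one can compute in polynomial time a set $B\subseteq X$ that meets every piece of $\N_1$ and $\N_2$ in an independent set and has the following properties:
\begin{enumerate}[(i)]
\item every critical piece $N$ satisfies $\sigma_N(X\setminus B)\ge\rho(N)-a$;
\item for $l\in\{1,2\}$ and every integer $i$, summing over the critical pieces $N\in\N_l$ of level at least $i$,
\[
\sum_N|B\cap V(N)|\ge\Big(1-\frac{460g}{D}\Big)\sum_N\rnk(N).
\]
\end{enumerate}
\end{theorem}

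Most of the paper is devoted to this theorem, so we outline its proof. Suppose that both matroids are unions of $m$ bases, and that we look for a common base whose complement is a union of $m-1$ bases in both. This gives four matroid constraints, and the polytope is not integral. The extra tight constraints at a vertex are flats of maximum density in the complement. Along such a flat the matroid can be split \emph{permanently}, as in the density-based decomposition. Hence, if we remove bases one after the other, the total number of extra constraints is bounded by the ranks. Each of them costs $O(\log n)$ elements, so one of the removed bases is nearly a common base.

This is only a global count, and the losses could all fall on the few pieces of highest level. To obtain (ii), we fix pieces of $\N_2$ of small total rank $h$ and improve a current solution $J$ inside them. The first matroid may have a huge rank, but it has to be respected exactly only on a flat of rank at most $2h$ that contains $J$. An element outside that flat can only be the last element of an augmenting path, so it suffices that a constant fraction of these elements be usable. We can therefore constrain them approximately, and this turns out to cost nothing. Finally, the solutions for the different levels are merged using a theorem of Kundu and Lawler~\cite{KL}.

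\paragraph*{Application to Coloring}

Repeated use of Theorem~\ref{thm:thin} gives our main result. Matroids are given by independence oracles.

\begin{theorem}\label{thm:main}
For any two loopless matroids on $n$ elements,
\[
\chi(\M_1\cap\M_2)\le\Delta+O(\log^2n\cdot\log^2\Delta),
\]
and such a coloring can be computed in deterministic polynomial time.
\end{theorem}

This should be compared with the following result. The existential part of its first statement is due to Aharoni and Berger~\cite{AB}.

\begin{theorem}[from \cite{AMPSZ}]\label{thm:known}
A coloring with $2\Delta$ colors can be computed in polynomial time. If $\Delta\ge C\log n$ for a suitable constant $C$, a randomized polynomial-time algorithm finds, with high probability, a coloring with $\Delta+O(\Delta^{4/5}\log^{1/5}n)$ colors.
\end{theorem}

Thus the additive error drops from a power of $\Delta$ to $O(\log^4 n)$. As $\Delta$ is a lower bound on the optimum, Theorem~\ref{thm:main} is also an additive polylogarithmic approximation algorithm.

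\begin{remark}
We do not prove Conjecture~\ref{conj} itself, and our error depends on $n$. Theorem~\ref{thm:main} improves on Theorem~\ref{thm:known} once $\Delta\ge\log^3n$ and $n$ is large. For $\Delta\le\log^2 n$ it gives nothing new.
\end{remark}

\paragraph*{Density-Based Decomposition and Iterative Refinement}

The decomposition of~\cite{HS} is a form of the principal partition of a matroid~\cite{Fuj}. From~\cite{HS} we take the view of densities as degrees, and the idea of measuring progress by a convex function of the densities in both matroids. Their decomposition is recomputed after each update. Ours is only ever refined, and both of our amortization arguments depend on this.

Splitting a matroid along a tight set while rounding a linear program is the iterative refinement of Linhares, Olver, Swamy, and Zenklusen~\cite{LOSZ}. Dropping constraints with few fractional variables goes back to Beck and Fiala~\cite{BF}. Long alternating paths are cut in order to meet side constraints in~\cite{CVZ,GRSZ}, and repeated bisection is used for necklace splitting in~\cite{AG}. The way we enlarge a flat in Lemma~\ref{lem:round} resembles the chains of~\cite{FSZ}.

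\paragraph*{Related Work}

Berger and Guo~\cite{BG} sharpened the bound $2\Delta$ to $\chi(\M_1)+\chi(\M_2)$, also for list coloring. Computing $\chi(\M_1\cap\M_2)$ exactly requires exponentially many oracle calls~\cite{BS}. Rota's basis conjecture asserts that $\Delta$ colors suffice in a special case where one matroid is a partition matroid, and Montgomery and Sauermann~\cite{MS} proved that $(1+o(1))\Delta$ colors suffice there. The closest work to ours is that of Arndt, Moseley, Pruhs, Swamy, and Zlatin~\cite{AMPSZ}. They also remove common independent sets to lower the maximum density, but they sample these sets by swap rounding~\cite{CVZ} and rely on concentration. For more than two matroids, see~\cite{ABGK,AAMPZ,AMPSZ}.

\section{Density-Based Decomposition}

We write $N|F$ for a restriction and $N/F$ for a contraction, and refer to~\cite{Sch} for background. We use the following classical results, due mostly to Edmonds (see \cite[Chapters 41--42]{Sch}). Let $p$ be a positive integer.
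\begin{itemize}
\item A set $R\subseteq V(N)$ is a union of $p$ independent sets if and only if $\rho^+_N(R)\le p$. It contains $p$ disjoint bases of $N$ if and only if $\sigma_N(R)\ge p$.
\item The unions of $p$ independent sets form a matroid, the \emph{$p$-fold union} of $N$. Its polytope consists of the vectors $0\le w\le1$ with $\rho^+_N(w)\le p$.
\item The intersection of two matroid base polytopes is integral.
\end{itemize}
By its definition, strength is monotone and superadditive: $\sigma_N(w+w')\ge\sigma_N(w)+\sigma_N(w')$. Also, $\sigma_N(R)$ does not change if we restrict $N$ to a spanning set that contains $R\cap V(N)$. We need one more known result.

\begin{theorem}[from \cite{KL}]\label{thm:KL}
Let $I_1$ and $I_2$ be common independent sets of two matroids. One can find in polynomial time a common independent set contained in $I_1\cup I_2$ that spans $I_1$ in the first matroid and spans $I_2$ in the second.
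\end{theorem}

All our linear programs are built from the following kind of constraint.

\begin{definition}
A \emph{bound} consists of a loopless matroid $N$, a rational $\gamma\ge0$, and a vector $w$ on $V(N)$ whose coordinate at $e$ is $0$, $1$, $x_e$, or $1-x_e$, where $x_e\in[0,1]$ is a variable. An \emph{upper bound} requires $\rho^+_N(w)\le\gamma$, and a \emph{lower bound} requires $\sigma_N(w)\ge\gamma$. The bound holds \emph{with error $L$} if it holds with $\gamma$ replaced by $\gamma+L$, respectively $\gamma-L$.

A flat $F$ with $\emptyset\ne F\ne V(N)$ is \emph{tight} if $w(F)=\gamma\cdot\rnk_N(F)$, respectively $w(V(N)\setminus F)=\gamma\cdot(\rnk(N)-\rnk_N(F))$. To \emph{split} the bound along $F$ is to replace it by the two bounds of the same kind, and with the same $\gamma$, on $N|F$ and $N/F$.
\end{definition}

\begin{proposition}\label{prop:split}
Let $N$ be loopless, and let $F$ be a flat with $\emptyset\ne F\ne V(N)$.
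\begin{enumerate}[(i)]
\item The matroids $N|F$ and $N/F$ are loopless, and their ranks add up to $\rnk(N)$. For every $U$,
\[
\rnk_{N|F}(U\cap F)+\rnk_{N/F}(U\setminus F)\le\rnk_N(U).
\]
Moreover, $\rho^+_N(w)\le\max(\rho^+_{N|F}(w),\rho^+_{N/F}(w))$ and $\sigma_N(w)\ge\min(\sigma_{N|F}(w),\sigma_{N/F}(w))$.
\item If a bound holds and $F$ is tight, then both bounds obtained by splitting hold. If it is an upper bound with $w(V(N))=\gamma\cdot\rnk(N)$, then both new bounds satisfy the corresponding equality.
\item Changing $L$ coordinates of $w$ within $[0,1]$ changes $\rho^+_N(w)$ and $\sigma_N(w)$ by at most $L$.
\item If a bound holds for $w$ and has no tight flat, then it holds for all $w'\ge0$ close enough to $w$ with $w'(V(N))=w(V(N))$.
\end{enumerate}
\end{proposition}

The \emph{density-based decomposition} of a loopless matroid $N$~\cite{HS} is built as follows. Let $F$ be the largest set maximizing $|F|/\rnk_N(F)$; it is a flat. Output the piece $N|F$, and continue with $N/F$ until no element is left. The pieces are uniformly dense, their densities decrease, and their ranks add up to $\rnk(N)$. The first density is $\rho^+_N(V(N))$. The last density is at least $\sigma_N(V(N))$, as one sees by taking for $U$ the union of all the other pieces. By Proposition~\ref{prop:split}~(i), a set that meets every piece in an independent set is independent in $N$.

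The next lemma is a version of the Beck--Fiala theorem for bounds. Its proof, and that of Proposition~\ref{prop:split}, are in Appendix~\ref{app}.

\begin{lemma}\label{lem:halve}
Consider a family of bounds that all hold when every variable equals $1/2$. If each variable appears in at most $L$ bounds, then one can find in polynomial time a $0/1$ assignment for which all the bounds hold with error $L$.
\end{lemma}

\section{Thin Common Independent Sets}

We begin with the amortization argument. The elements of $W$ in the statement are called \emph{sinks}. They will be the last elements of augmenting paths.

\begin{lemma}\label{lem:peel}
Let $\K_1$ and $\K_2$ be matroids on $E_1$ and $E_2$, where each $E_l$ is a disjoint union of $m\ge2$ bases of $\K_l$. Let $S=E_1\cap E_2$, with $|S|\le n$, and let $q=\rnk_{\K_1}(S)+\rnk(\K_2)$.

Let $W\subseteq E_2\setminus S$. Consider a family of \emph{sink bounds}, each of which is an upper bound on $x$ or a lower bound on $\one-x$, where $x$ is zero outside $W$. Suppose that each element of $W$ appears in at most two of them, and that they all hold for $x=\frac2m\one_W$. Then one can find in polynomial time a set $B\subseteq S\cup W$ such that:
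\begin{enumerate}[(i)]
\item for $l\in\{1,2\}$, the set $B\cap E_l$ is independent in $\K_l$, and $E_l\setminus B$ contains $m-1$ disjoint bases of $\K_l$;
\item the sink bounds hold with error $24$ for $x=\one_{B\cap W}$;
\item $|B|\ge\rnk(\K_2)-\frac2m\big(|E_2\setminus(S\cup W)|+q\cdot(18\log_2n+30)\big)$.
\end{enumerate}
\end{lemma}

Note that the rank of $\K_1$ does not appear in (iii). Only the rank of $S$ does.

\begin{proof}
We perform steps $j=0,\dots,\lceil m/2\rceil-1$. Step $j$ removes a base $A_l^j$ of $\K_l$ from each \emph{side} $l\in\{1,2\}$, and $B$ will be taken from the best step. Put $m_j=m-j$, so that $m_j\ge\max(2,m/2)$.

Before step $j$, the remaining elements of side $l$ are partitioned into \emph{blocks}. Each block is a loopless matroid whose ground set is a disjoint union of $m_j$ bases, and taking one base from each block always gives a base of $\K_l$. Initially $\K_l$ is the only block of side $l$.

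The elements of $S$ start out \emph{shared} between the two sides. We will sometimes \emph{cut} a shared element, after which it is treated as two unrelated copies, one on each side.

\medskip\noindent\emph{The linear program of step $j$.}
There is a variable $x_e\in[0,1]$ for each remaining element or copy, with a single variable for a shared element. For each block $N$ we impose a \emph{selection} bound and a \emph{remainder} bound, each with an equality:
\begin{align*}
\rho^+_N(x)&\le1, & x(V(N))&=\rnk(N),\\
\rho^+_N(\one-x)&\le m_j-1, & (\one-x)(V(N))&=(m_j-1)\cdot\rnk(N).
\end{align*}
We also impose the sink bounds, with $x_e=0$ for the sinks removed in earlier steps. Setting all variables to $1/m_j$ gives a feasible point.

We repeatedly move to a vertex of the current polytope and apply the first possible rule among the following:
\begin{enumerate}
\item fix all the variables that are equal to $0$ or $1$ (those not fixed are called \emph{live});
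\item split a bound along a tight flat, keeping the equalities in the case of a selection or remainder bound;
\item drop a sink bound that has at most $24$ live variables.
\end{enumerate}
By Proposition~\ref{prop:split}~(ii), the current point stays feasible. If no rule applies at a vertex, we say that we are \emph{stuck}. The matroids of the current selection and remainder bounds are called \emph{selection cells} and \emph{remainder cells}.

We \emph{mark} all the elements of side $2$. On side $1$ we mark those that are shared at the start of step $j$, and they keep their mark if they are cut during the step. A remainder cell is marked if it contains a marked element. Let $q_j$ be the value, at the end of step $j$, of
\begin{equation}\label{eq:extra}
\sum_{\text{blocks }N}\max\big(0,\ (\text{number of marked remainder cells in }N)-1\big).
\end{equation}
This sum never decreases during the step.

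A \emph{node} is a selection cell or an unmarked remainder cell that contains a live variable. The live variables of a node have an integer sum, so when we are stuck there are at least two of them. A node with exactly two is a \emph{link}, and any other node is a \emph{junction}. The two variables of a link have sum $1$, so they get fixed at the same time. Until then no split can separate them, since every cell has an integer sum.

A live shared variable lies in exactly two nodes, namely its selection cells. A live variable that is marked but not shared lies in exactly one node. A live unmarked variable lies in one or two. Hence the links connect the live variables into paths and cycles, which we call \emph{threads}. Whenever a variable lies in two nodes, exactly one of them is a selection cell of side $1$. So every cyclic thread has even length.

\begin{claim}\label{cl:threads}
When we are stuck, there are at most $6q_j$ threads.
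\end{claim}

\begin{proof}
Let $t$ be the number of threads. Adding alternately $+1$ and $-1$ along a thread preserves the sum in every link. These directions span a space of dimension $t$. We count the further equations needed to preserve the sum in every bound.
\begin{itemize}
\item Each junction contains at least three of the at most $2t$ ends of threads. So there are at most $2t/3$ junctions.
\item In a block, the selection cells and the remainder cells partition the same variables. So the equation of one marked remainder cell follows from those of the other cells of the block. By~\eqref{eq:extra}, the marked cells need at most $q_j$ equations.
\item A live sink lies in only one node, so it is an end of a thread. There are thus at most $2t$ live sinks, and at most $2\cdot2t/24=t/6$ sink bounds have not been dropped.
\end{itemize}
If $t>2t/3+q_j+t/6$, some non-zero direction preserves all these sums. Since all live variables are fractional and no flat is tight, Proposition~\ref{prop:split}~(iv) allows a small move both ways along it. This is impossible at a vertex.
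\end{proof}

\noindent\emph{Cutting.}
Suppose that we are stuck and some shared variable is live. In each thread that contains shared variables, we cut the first, the last, and a median one; a cyclic thread is read from an arbitrary starting point. Both copies keep the current value. We then resume the three rules.

After such a phase, every live shared variable lies on a path of links between two copies of cut elements. These copies are marked, so they never belong to a second node. The path is therefore a whole thread, and it remains one until it is fixed or cut again. Consequently, each phase at least halves the maximum number of shared variables on a thread. There are at most $\log_2n+1$ phases, and by Claim~\ref{cl:threads} each of them cuts at most $18q_j$ elements.

\medskip\noindent\emph{Ending the step.}
Eventually we are stuck with no live shared variable. At most $12q_j$ sinks are live. We \emph{abandon} them and drop the remaining sink bounds.

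The two sides now have no live variable in common. On each side, the constraints say that $x$ lies in the base polytope of the direct sum of the selection cells, and that $\one-x$ lies in the base polytope of the $(m_j-1)$-fold union of the direct sum of the remainder cells. This is an intersection of two base polytopes, and the fixed variables select a non-empty face of it. We pick an integral point of that face, and let $A_l^j$ be its support.

The set $A_l^j$ is a base of $\K_l$. An element that is still shared belongs to both $A_1^j$ and $A_2^j$, or to neither. After deleting $A_l^j$, every remainder cell is a disjoint union of $m_j-1$ bases and has the same rank as before. These cells are the blocks of step $j+1$.

\begin{claim}\label{cl:total}
We have $\sum_jq_j\le q$.
\end{claim}

\begin{proof}
Consider the sum, over all blocks $N$, of $\max(0,r_N-1)$, where $r_N$ is the rank in $N$ of its marked elements. Initially it is at most $q$. Suppose that a block $N$ is split into remainder cells, $p\ge1$ of which are marked. By Proposition~\ref{prop:split}~(i), the ranks of the marked elements in these cells add up to at most $r_N$, and each of these $p$ ranks is at least one. So the sum drops by at least $p-1$. Deleting elements or removing marks cannot increase it, and no element gains a mark from one step to the next.
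\end{proof}

Call an element of $E_2$ \emph{lost} if it lies outside $S\cup W$, or if it is cut or abandoned in some step. By Claim~\ref{cl:total}, at most $|E_2\setminus(S\cup W)|+q\cdot(18\log_2n+30)$ elements are lost. The bases $A_2^j$ are disjoint and there are at least $m/2$ of them. Choose $j$ such that $A_2^j$ has the fewest lost elements, and let $B$ be the set of its other elements. This gives (iii).

We have $B\cap E_l\subseteq A_l^j$. The $j$ earlier bases and the $m_j-1$ bases left after step $j$ are disjoint and avoid $A_l^j$. This gives (i).

For (ii), consider a sink bound at the moment when it is dropped in step $j$. If it is dropped by rule 3, then on its ground set $\one_{B\cap W}$ is at most the current vector $x$ with at most $24$ coordinates raised to $1$. If it is dropped at the end of the step, then $\one_{B\cap W}\le x$. Lowering $x$ preserves sink bounds. So in both cases the bound holds with error $24$, by Proposition~\ref{prop:split}~(iii). Proposition~\ref{prop:split}~(i) carries this back to the original bounds.
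\end{proof}

We now turn to the setting of Theorem~\ref{thm:thin}. For the rest of this section, $\M_l$ denotes the direct sum of the pieces of $\N_l$. We say that a set $Y\subseteq X$ has \emph{loss} at most $y$ if $\sigma_N(X\setminus Y)\ge\rho(N)-y$ for every critical piece $N$ of $\N_1$ and $\N_2$. The empty set has loss $0$. The next lemma improves a solution inside prescribed pieces while increasing the loss only by a constant.

\begin{lemma}\label{lem:round}
Let $H$ be the union of the ground sets of some critical pieces of $\N_2$, of total rank $h$. Let $Y$ have loss at most $y\le g$, and let $J\subseteq Y\cap H$ be a common independent set. One can find in polynomial time a set $Y'\supseteq Y$ of loss at most $y+40$ and a common independent set $J'\subseteq Y'\cap H$ such that
\[
|J'|\ge\frac{39}{40}|J|+\frac1{40}\Big(1-\frac{456g}{D}\Big)h .
\]
The same holds with the roles of $\N_1$ and $\N_2$ exchanged.
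\end{lemma}

\begin{proof}
Put $X'=X\setminus Y$, $m=\lfloor D/2\rfloor-g-5$, and $p=\lceil D/2\rceil+5$. For a critical piece $N$, put $s_N=\rho(N)-y$ and $m_N=\lfloor s_N/2\rfloor-5$. Since $80\le g\le D/10$ and $D-2g\le s_N\le D$, we have
\[
D/4\le m\le m_N\le p\qquad\text{and}\qquad p-m\le g+11 .
\]

\noindent\emph{A flat of small rank.}
Choose $F$ with $J\subseteq F\subseteq X$ that maximizes $|F|-2D\cdot\rnk_{\M_1}(F)$. Comparing $F$ with its supersets shows that $\M_1/F$ is loopless and has maximum density at most $2D$. Comparing it with $J$, and using $|F|\le D\cdot\rnk_{\M_1}(F)$, shows that
\begin{equation}\label{eq:flat}
\rnk_{\M_1}(F)\le2|J|\le2h .
\end{equation}

\noindent\emph{Two halves.}
The new elements inside $F$ and those outside $F$ will be kept thin by different arguments. We therefore take them from different halves of the first matroid. For $Z\subseteq X'$, define
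\[
P=(H\cap F\cap Z)\cup\big((H\cap X')\setminus(F\cup Z)\big).
\]
We choose $Z$ so that:
\begin{itemize}
\item $\rho^+_N(Z)\le D/2+5$ for every $N\in\N_1$;
\item $\sigma_N(Z)\ge s_N/2-5$ and $\sigma_N(X'\setminus Z)\ge s_N/2-5$ for every critical $N\in\N_1$;
\item $\sigma_N(P)\ge s_N/2-5$ and $\sigma_N(X'\setminus P)\ge s_N/2-5$ for every piece $N\in\N_2$ inside $H$.
\end{itemize}
Without the terms $\pm5$, these are bounds in the variables $x=\one_Z$, on the pieces restricted to $X'$. They hold at $x=1/2$, and each variable appears in at most five of them. So Lemma~\ref{lem:halve} provides $Z$.

\medskip\noindent\emph{The matroids $\K_1$ and $\K_2$.}
In each piece $N\in\N_2$ inside $H$, the set $P$ contains $m_N$ disjoint bases. Keep $m$ of them and put the others aside. Let $E_2$ be the union of the kept bases, and let $\K_2=\M_2|E_2$. It has rank $h$. By the definition of $P$, we have $E_2\cap F=E_2\cap Z$.

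For $N\in\N_1$, let $C_N=E_2\cap F\cap V(N)$. As $C_N\subseteq Z$, we can partition it into $p$ independent sets.
\begin{itemize}
\item Suppose that $N$ is critical. The union of the $m_N$ largest of these sets is independent in the $m_N$-fold union of $N$. So it extends, inside $Z$, to a disjoint union of $m_N$ bases of $N$. Keep the $m$ bases that have the most elements of $C_N$, and put the others aside.
\item Suppose that $N$ is not critical. Take the $m$ largest sets, complete each to a base with new parallel copies of elements of $N$, and keep these $m$ bases.
\end{itemize}
In both cases the kept bases contain at least $(m/p)|C_N|$ elements of $C_N$. Let $E_1$ be the union of all these kept bases, and let $\K_1$ be the direct sum of the corresponding matroids.

Then $S=E_1\cap E_2$ is contained in $F$. Put $W=E_2\setminus F$, which is contained in $X'\setminus Z$. By~\eqref{eq:flat}, the parameter $q$ of Lemma~\ref{lem:peel} is at most $3h$. Moreover,
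\[
|E_2\setminus(S\cup W)|\le(1-m/p)\cdot mh\le(g+11)h .
\]

\noindent\emph{The sink bounds.}
We require $\rho^+(x)\le16$ in the matroid $(\M_1/F)|W$. For each critical $N\in\N_1$, we require $\sigma(\one-x)\ge s_N/2-9$ in the restriction of $N$ to $X'\setminus Z$. These bounds hold for $x=\frac2m\one_W$, because $4D/m\le16$ and $(1-2/m)(s_N/2-5)\ge s_N/2-9$.

Lemma~\ref{lem:peel} now gives a set $B\subseteq H\cap X'$. It is independent in $\M_2$, and $B\cap F=B\cap S$ is independent in $\M_1$. The set $B\setminus F$ has maximum density at most $40$ in $\M_1/F$, so it is a union of $40$ independent sets of that matroid. Since $g\ge\max(80,\log_2 n)$,
\[
|B|\ge h-\frac8D\,(g+54\log_2n+101)\,h\ge\Big(1-\frac{456g}{D}\Big)h .
\]

\noindent\emph{The loss.}
Let $Y'=Y\cup B$. Consider a critical piece $N\in\N_1$. The set $Z\setminus B$ contains $m_N-1$ disjoint bases of $N$, namely the $m-1$ given by Lemma~\ref{lem:peel}~(i) and those put aside. Hence $\sigma_N(Z\setminus B)\ge s_N/2-7$. By Lemma~\ref{lem:peel}~(ii), $\sigma_N(X'\setminus(Z\cup B))\ge s_N/2-33$. Adding the two gives $\sigma_N(X\setminus Y')\ge s_N-40$.

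For a piece $N\in\N_2$ inside $H$, we get in the same way $\sigma_N(P\setminus B)\ge s_N/2-7$, while $X'\setminus P$ is untouched. So $\sigma_N(X\setminus Y')\ge s_N-12$. The other pieces of $\N_2$ do not meet $B$. Thus $Y'$ has loss at most $y+40$.

\medskip\noindent\emph{The augmentation.}
Let $\M_1'$ be the direct sum of $\M_1|F$ and the free matroid on $X\setminus F$. Both $J$ and $B$ are independent in $\M_1'$ and in $\M_2$. By Theorem~\ref{thm:KL}, there is a set $B^*\subseteq J\cup B$, independent in both, that spans $J$ in $\M_1'$ and spans $B$ in $\M_2$. In particular, $|B^*\cap F|\ge|J|$ and $|B^*|\ge|B|$.

At least a fortieth of $B^*\setminus F$ is independent in $\M_1/F$. Let $J'$ be the union of such a subset with $B^*\cap F$. It is a common independent set of $\M_1$ and $\M_2$, and
\[
|J'|\ge\frac{39}{40}|B^*\cap F|+\frac1{40}|B^*|\ge\frac{39}{40}|J|+\frac1{40}|B| . \qedhere
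\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
For $l\in\{1,2\}$, the sets of pieces in (ii) form a chain with at most $K$ non-empty members. Start with $Y=\emptyset$ and treat these members one after the other, letting $Y$ grow throughout. For a member with ground set $H$ and total rank $h$, start from $J=\emptyset$ and apply Lemma~\ref{lem:round} $T$ times. Since $(39/40)^T\le1/D$, we end with a common independent set $J_H\subseteq Y\cap H$ of size at least
\[
\Big(1-\frac1D\Big)\Big(1-\frac{456g}{D}\Big)h .
\]
Therefore $|J_H|\ge(1-460g/D)h$. (If the second factor is negative, this holds trivially.) There are at most $2KT$ applications in total, so the loss of $Y$ never exceeds $80KT=a\le g$. Every subset of the final $Y$ thus satisfies (i).

It remains to merge the sets $J_H$. If an independent set of $\M_l$ spans another one, then it has at least as many elements in each piece of $\N_l$, because $\M_l$ is a direct sum.

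Let $H_1\subset H_2\subset\cdots$ be the chain for $l=2$, and let $I_0=\emptyset$. By Theorem~\ref{thm:KL}, there is a common independent set $I_i\subseteq J_{H_i}\cup I_{i-1}\subseteq H_i$ that spans $J_{H_i}$ in $\M_1$ and spans $I_{i-1}$ in $\M_2$. Then $|I_i|\ge|J_{H_i}|$, and every later set of the sequence has at least $|I_i|$ elements in $H_i$. So the last set, say $B_2$, satisfies (ii) for $l=2$.

Symmetrically, we obtain a set $B_1\subseteq Y$ that satisfies (ii) for $l=1$. A last use of Theorem~\ref{thm:KL} gives a common independent set $B\subseteq B_1\cup B_2$ that spans $B_l$ in $\M_l$ for both $l$. This set satisfies (i) and (ii).
\end{proof}

\section{Application to Coloring}

Here $\M_1$ and $\M_2$ are again the input matroids, and we may assume that $\Delta\ge2$. We set
\[
\lambda=\lceil\log_2(2n^3)\rceil,\quad K=2\lambda,\quad T=\lceil40\ln\Delta\rceil,\quad a=80KT,\quad\theta=2a,\quad g=\theta\lambda .
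\]
Thus $g=O(\log^2n\cdot\log\Delta)$. The coloring is computed by Algorithm~\ref{alg}.

\begin{algorithm}[h]
\caption{Coloring the intersection of two matroids}\label{alg}
\begin{algorithmic}[1]
\State $X\gets V$; let $\N_l$ be the density-based decomposition of $\M_l$, for $l\in\{1,2\}$
\While{$X\ne\emptyset$ and the largest density $D$ of a piece is at least $12000g$}
\State give each piece $N$ with $\rho(N)\ge D-g$ the level $\ell(N)=\lfloor\log_2\rnk(N)\rfloor+\lfloor\rho(N)/\theta\rfloor$
\State compute $B$ using Theorem~\ref{thm:thin}, give it a new color, and set $X\gets X\setminus B$
\State replace each piece $N$ by the density-based decomposition of $N|(V(N)\setminus B)$
\EndWhile
\State color $X$ using the first statement of Theorem~\ref{thm:known}
\end{algorithmic}
\end{algorithm}

At all times, a set that meets every piece of $\N_l$ in an independent set is independent in $\M_l$. So the coloring is valid. The value $D$ never increases, hence $D\le\Delta\le n$. The levels take at most $\log_2n+\lambda+1\le K$ values, so Theorem~\ref{thm:thin} applies.

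We measure progress by the potential
\[
\Phi=\sum_{N\in\N_1}\phi(N)+\sum_{N\in\N_2}\phi(N),\qquad\text{where}\quad\phi(N)=\rnk(N)^2\cdot2^{\rho(N)/\theta}.
\]
The rank is squared so that breaking up a piece releases potential. The next lemma shows that, when the removed set is thin, this pays for any imbalance between the new pieces. A piece then behaves just like a vertex.

\begin{lemma}\label{lem:piece}
Let $N$ be a critical piece, let $\beta=|B\cap V(N)|/\rnk(N)$, and let $N_1,\dots,N_p$ be the pieces that replace $N$. Then $\sum_i\phi(N_i)\le2^{-\beta/\theta}\phi(N)$.
\end{lemma}

\begin{proof}
Write $r,\rho$ for the rank and density of $N$, and $r_i,\rho_i$ for those of $N_i$. Let $\tau=\rho-\beta$. By Theorem~\ref{thm:thin}~(i), the set $V(N)\setminus B$ spans $N$ and has strength at least $\rho-a$. Hence
\[
\sum_ir_i=r,\qquad\sum_ir_i\rho_i=r\tau,\qquad\tau-a\le\rho_i\le\tau+1 .
\]
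We must show that $\sum_ir_i^2\,2^{(\rho_i-\tau)/\theta}\le r^2$. Number the pieces so that $r_1$ is the largest rank, and write $r_1=(1-z)r$.

If $z\ge1/2$, the sum is at most $2\sum_ir_i^2\le2r_1r\le r^2$. Otherwise,
\[
r_1(\rho_1-\tau)=\sum_{i>1}r_i(\tau-\rho_i)\le azr,
\]
and so $\rho_1-\tau\le2az=\theta z$. The sum is then at most $r^2\big((1-z)^22^z+2z^2\big)$. This is at most $r^2$, because $(1-z)2^z\le1$ and $2z^2\le z$.
\end{proof}

\begin{lemma}\label{lem:step}
One iteration of Algorithm~\ref{alg} multiplies $\Phi$ by at most $2^{-(1-2800g/D)/\theta}$.
\end{lemma}

\begin{proof}
Define $\beta(N)$ as in Lemma~\ref{lem:piece} for a critical piece, and put $\beta(N)=0$ for any other piece. The conclusion of that lemma then holds for all pieces, since the new densities are at most $\rho(N)$ and the new ranks add up to at most $\rnk(N)$. Using $2^u\le1+u$ for $u\in[0,1]$, the new potential is at most
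\begin{equation}\label{eq:phi}
2^{-1/\theta}\Big(\Phi+\frac1\theta\sum_N\phi(N)\,(1-\beta(N))\Big).
\end{equation}

Since $\Phi\ge2^{D/\theta}$, the non-critical pieces contribute at most $2n^2\,2^{(D-g)/\theta}\le\Phi/n\le\Phi/D$ to the sum.

For a critical piece we have $2^{\ell(N)}\le\phi(N)/\rnk(N)\le4\cdot2^{\ell(N)}$. The function $N\mapsto2^{\ell(N)}$ is a non-negative combination of the indicators of the conditions $\ell(N)\ge i$. So, summing over critical pieces, Theorem~\ref{thm:thin}~(ii) gives
\[
\sum_N\phi(N)(1-\beta(N))\le4\sum_N2^{\ell(N)}\big(\rnk(N)-|B\cap V(N)|\big)
\le\frac{1840g}{D}\sum_N2^{\ell(N)}\rnk(N)\le\frac{1840g}{D}\,\Phi .
\]
Hence~\eqref{eq:phi} is at most $2^{-1/\theta}\Phi\cdot(1+1841g/(\theta D))$. We conclude with $1+u\le2^{3u/2}$ for $u\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the loop runs $t\ge1$ times, and let $\Psi_0,\dots,\Psi_{t-1}$ be the values of $\theta\log_2\Phi$ at the start of the iterations. As $2^{D/\theta}\le\Phi\le2n^2\,2^{D/\theta}$, at iteration $i$ we have
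\[
1\le D\le\Psi_i\le D+g\le2D .
\]
Lemma~\ref{lem:step} and the condition $D\ge12000g$ give
\[
\Psi_i-\Psi_{i+1}\ge1-\frac{2800g}{D}\ge\max\Big(\frac34,\ 1-\frac{5600g}{\Psi_i}\Big).
\]
The first bound in the maximum, together with $\Psi_0\le2\Delta$, shows that $\sum_i1/\Psi_i=O(\log\Delta)$. Summing the second bound then yields
\[
t-1\le\Psi_0+5600g\sum_i\frac1{\Psi_i}\le\Delta+O(g\log\Delta).
\]

When the loop ends, $X$ has maximum density less than $12000g$ in both $\M_1$ and $\M_2$. So the last line uses at most $24000g$ colors. In total we use $\Delta+O(g\log\Delta)=\Delta+O(\log^2n\cdot\log^2\Delta)$ colors. The running time is discussed in Appendix~\ref{app}.
\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Write $r$ for the rank function of $N$, and $E$ for $V(N)$.

For (i), the matroid $N/F$ is loopless because $F$ is a flat. The rank inequality reads $r(U\cap F)+r(U\cup F)-r(F)\le r(U)$, which is submodularity. It implies the inequality on $\rho^+$. If both minors give $w$ a strength of at least $\gamma\ge0$, then
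\[
w(E\setminus U)\ge\gamma\big(r(F)-r(U\cap F)\big)+\gamma\big(r(E)-r(U\cup F)\big)\ge\gamma\big(r(E)-r(U)\big).
\]

For (ii), an upper bound clearly passes to $N|F$. For $U\subseteq E\setminus F$, tightness gives
\[
w(U)=w(U\cup F)-w(F)\le\gamma\big(r(U\cup F)-r(F)\big),
\]
so it also passes to $N/F$. The equalities follow by subtraction. A lower bound passes to $N/F$ by applying it to the sets that contain $F$. For $U\subseteq F$, tightness gives
\[
w(F\setminus U)=w(E\setminus U)-w(E\setminus F)\ge\gamma\big(r(F)-r(U)\big),
\]
so it also passes to $N|F$.

For (iii), the numerators in Definition~\ref{def:density} change by at most $L$, and the denominators are at least one.

For (iv), when $w'\ge0$ it suffices to check the inequalities of a bound on flats. For the flats $\emptyset$ and $E$, they are trivial or depend only on $w'(E)$. For all other flats they are strict at $w$.
\end{proof}

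\begin{proof}[Proof of Lemma~\ref{lem:halve}]
We repeatedly move to a vertex of the polytope defined by the current bounds and by $0\le x\le1$. We then fix the integral variables, or split a bound along a tight flat, or drop a bound with at most $L$ live variables. The current point stays feasible, and each variable still appears in at most $L$ bounds.

Suppose that $f>0$ variables are live and that no rule applies. Each remaining bound has more than $L$ live variables, so there are fewer than $f$ bounds. Some non-zero direction therefore preserves $w(V(N))$ in all of them. By Proposition~\ref{prop:split}~(iv), we can move both ways along it, which is impossible at a vertex.

So all variables get fixed. By Proposition~\ref{prop:split}~(iii), each dropped bound holds with error $L$. By Proposition~\ref{prop:split}~(i), so does each original bound.
\end{proof}

\paragraph*{Running Time}
All the matroids that we use are built from $\M_1$ and $\M_2$ by taking minors, direct sums, and parallel copies, and they have polynomially many elements. A bound on $k$ elements is split fewer than $k$ times. Hence Lemmas~\ref{lem:halve} and~\ref{lem:peel} apply their rules polynomially many times.

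Submodular function minimization separates a bound, finds a tight flat, computes a density-based decomposition, and finds the set $F$ of Lemma~\ref{lem:round}. Every $\gamma$ is a rational number of $O(\log n)$ bits and every fixed value is $0$ or $1$, so the ellipsoid method finds vertices in polynomial time~\cite{Sch}. The potential $\Phi$ is used only in the analysis. The remaining operations are matroid union, matroid intersection, Theorem~\ref{thm:KL}, and the $2\Delta$-coloring algorithm of Theorem~\ref{thm:known}. All of them are deterministic.

\end{document}
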